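\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Spectral gap for surfaces with cusps]{Spectral gap and control of cusp forms\\ for hyperbolic surfaces with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-elementary geometrically finite hyperbolic surface of infinite area has an essential spectral gap, with a polynomial resolvent bound. This removes convex cocompactness from the theorem of Bourgain--Dyatlov. For surfaces of finite area, arithmetic or not, the same estimate shows that every semiclassical measure of cusp forms has full support. In the presence of a cusp the trapped set is not compact, and the Fractal Uncertainty Principle is false for the limit set. We sort geodesics according to their excursions into the cusps, and show that each class decays for one of two reasons: porosity on most scales in many ranges of scales, or the nonlinearity of parabolic orbits.
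\end{abstract}

\maketitle

\section{Introduction}

The rate at which high frequency waves leave an open chaotic system is governed by its resonances, and one expects a strip below the real axis to contain only finitely many of them. The results which establish this without a pressure condition assume that the trapped set is compact. In this paper we remove that assumption for hyperbolic surfaces.

Let $\Gamma\subset PSL_2(\R)$ be a finitely generated, non-elementary Fuchsian group. Then $M=\Gamma\backslash\HH$ is geometrically finite: it consists of a compact part and finitely many cusps and funnels. The resolvent
\[
R(\lambda):=\big(-\Delta-\tfrac14-\lambda^2\big)^{-1},\qquad \Im\lambda>\tfrac12,
\]
extends meromorphically to $\mathbb C$ as a map $L^2_c(M)\to H^2_{\rm loc}(M)$ by \cite{GuZw}, and its poles are the resonances. If only finitely many of them satisfy $\Im\lambda>-\beta$, where $\beta>0$, then $M$ has an \emph{essential spectral gap} of size $\beta$. Our main result is the following.

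\begin{thm}\label{t:gap}
Suppose that $M$ has infinite area. Then there are $\beta,C_0,C_1>0$ such that for each $\chi\in C_c^\infty(M)$,
\begin{equation}\label{e:main}
\|\chi R(\lambda)\chi\|_{L^2\to L^2}\le C_\chi|\lambda|^{-1-C_1\min\{0,\Im\lambda\}}\log|\lambda|,\qquad |\lambda|>C_0,\quad \Im\lambda>-\beta .
\end{equation}
Thus $M$ has an essential spectral gap.
\end{thm}

For torsion-free $\Gamma$ it follows from \cite{BJP} that the Selberg zeta function has finitely many zeros in $\Re s>\frac12-\beta$. Infinite area is necessary, since the modular surface has infinitely many cusp forms. In finite area our argument gives instead a lower bound on these eigenfunctions.

\begin{thm}\label{t:cusp}
Suppose that $M$ has finite area, and let $b\in C_c^\infty(T^*M)$ not vanish identically on $S^*M$. Then there are $C,\lambda_0$ such that every $u\in L^2(M)$ with $-\Delta u=(\frac14+\lambda^2)u$, $\lambda\ge\lambda_0$, satisfies
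\[
\|u\|_{L^2}\le C\|\Op_{1/\lambda}(b)u\|_{L^2}.
\]
\end{thm}

Hence every semiclassical measure of cusp forms has full support, and their mass cannot escape entirely into the cusps. Together with unique continuation for the finitely many remaining eigenvalues, we get $\|u\|_{L^2(M)}\le C_U\|u\|_{L^2(U)}$ for each nonempty open $U\subset M$ and all $L^2$ eigenfunctions.

Let $\delta_\Gamma$ be the dimension of the limit set. When $\delta_\Gamma<\frac12$ a gap follows from the work of Patterson \cite{Pat} and Sullivan \cite{Su}, and Naud \cite{Na} enlarged it and reached $\delta_\Gamma=\frac12$. Dyatlov--Zahl \cite{DyZa} reduced the problem to a Fractal Uncertainty Principle (FUP), which Bourgain--Dyatlov \cite{BoDy} proved for all convex cocompact surfaces; see \cite{CoDy1} for explicit gaps near $\delta_\Gamma=\frac12$. The method has since been extended to planar obstacles \cite{Vac}, to surfaces of variable curvature \cite{Ta}, to real hyperbolic manifolds whose limit sets contain no circle \cite{Co}, \cite{Ta}, and, by Cunningham \cite{Cu}, to complex hyperbolic manifolds whose limit sets contain no complex circle. All of these works exclude cusps. A cusp forces $\delta_\Gamma>\frac12$ by \cite{Be}, so resonance-free strips adjacent to the first resonance, such as the one in \cite{LiPa}, give no essential gap in our sense.

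For compact $M$, Theorem~\ref{t:cusp} is due to Dyatlov--Jin \cite{DyJi2}; see also \cite{DJN}, \cite{ADM}. For Hecke eigenforms on congruence surfaces, much more is known by Lindenstrauss \cite{Li} and Soundararajan \cite{So}.

A cusp is a real obstruction to the method of \cite{DyZa}, \cite{BoDy}. Near a parabolic point the limit set contains a copy of $\{1/n\}$, so its $h$-neighborhood contains an interval of length $\asymp h^{1/2}$. Two such intervals carry a coherent state, and the FUP for the limit set fails with every positive exponent. Moreover, the endpoints of geodesics making repeated deep excursions look locally like arithmetic progressions, which saturate the uncertainty principle for the Fourier transform. Cohen--Dyatlov \cite{CoDy1}, \cite{CoDy2} overcome examples of this kind by combining a nonlinear phase with projection theorems. Nonlinearity is essential here too, but we need only van der Corput's lemma.

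Our approach is to propagate for a large multiple of the time $m=\log(1/h)$ and to sort trajectories by their height. The uncertainty principle pairs the backward endpoints of trajectories at time $t-m$ with their forward endpoints at time $t$. The forward endpoints form a porous set unless the trajectories are descending from a cusp, and the backward endpoints do so unless they are ascending. If the two sets are rarely porous together, then the descents must nearly repeat with period $m$. In that case each descent pairs a very small set of frequencies with a curved progression, and this gives a gain.

The argument borrows the use of endpoint sets from \cite{DyZa}, submultiplicativity from the discrete setting of \cite{DyJi1}, and the separation of trajectories by the time spent in an open set from \cite{DyJi2}. We also need an FUP for sets which are porous only on most scales, these scales depending on the point. We prove it through unique continuation, as in \cite{BoDy}, but with a quantitative form of Beurling's gap theorem \cite[Chapter VII]{Ko} in place of the Beurling--Malliavin theorem; compare \cite{JaMi}.

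Theorem~\ref{t:gap} applies, for example, to the Hecke groups generated by $z\mapsto-1/z$ and $z\mapsto z+w$, $w>2$, studied in \cite{NPS}, and to all non-elementary finitely generated subgroups of infinite index in $PSL_2(\mathbb Z)$. We know of no earlier essential gap for a non-elementary group with a cusp. The gap we obtain is very small, and we do not treat cusps in higher dimensions.

\section{Geometrically finite hyperbolic surfaces}

\subsection{Cusps and the height function}
Passing to a subgroup of finite index, we assume that $\Gamma$ is torsion-free. We refer to \cite[Chapter 2]{Bor} for the geometry of $M$. We identify sets and functions on $M$ with their lifts, and unit speed geodesics with their velocity curves in $SM$. For $X\subset\R$, the closed $\delta$-neighborhood is denoted $X(\delta)$.

The cusps lift to disjoint horoballs. Each of them equals $\{\Im z>1\}$, with stabilizer generated by $z\mapsto z+1$, in a suitable half-plane model, which we call its \emph{cusp model}. Define the \emph{height} by $H=\log\Im z$ in these horoballs and $H=0$ elsewhere. It is $1$-Lipschitz. In a half-plane model where the horoball has Euclidean diameter $\varDelta$ and touches $\R$ at $p$, the height and the boundary coordinate $g$ of the cusp model are
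\begin{equation}\label{e:horo}
H(z)=\log\frac{\varDelta\Im z}{|z-p|^2},\qquad g(x)={\rm const}\pm\frac{\varDelta}{x-p}.
\end{equation}
An \emph{excursion} of a geodesic $\gamma$ is a maximal time interval on which $H(\gamma(t))>0$. On a bounded excursion with midpoint $t'$,
\begin{equation}\label{e:tent}
H(\gamma(t))=H(\gamma(t'))-\log\cosh(t-t').
\end{equation}
Its two halves are its \emph{ascent} and its \emph{descent}.

\subsection{Dynamics}
\begin{defi}
A nonempty open set $\omega\subset SM$ is a \emph{target} if $M$ has finite area, or if $\omega$ contains all vectors based sufficiently far from the convex core.
\end{defi}

Given a target, put $\omega_k:=\{v:\dist(v,SM\setminus\omega)>k\vartheta\}$, where $\vartheta\in(0,1)$ is fixed so small that $\omega_4$ is a target. The set $-\omega$ of reversed vectors is also a target.

A \emph{front} is an arc with length in $[\frac14,1]$ of a horocycle, or of a circle of radius at least $1$. Its \emph{rays} are the geodesics issuing from it along the outward normal.

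\begin{lem}\label{l:front}
For each target $\omega$ and each $D$ there are $\nu,T_0>0$ such that every front containing a point of height at most $D$ has a subarc of length $\nu$, all of whose rays spend time at least $\nu$ in $\omega$ before time $T_0$.
\end{lem}

\begin{proof}
Every front has an interior ray which meets $\omega$. In infinite area this holds because the endpoints of the rays fill an arc and the limit set is nowhere dense. In finite area, thicken a subarc slightly in the weak stable directions to an open subset of $SM$, and use mixing of the geodesic flow. So the conclusion holds for each front with some $\nu,T_0$, which can be chosen locally uniformly. The fronts in question which are not far out in a funnel form a compact family modulo $\Gamma$. For the others the claim is clear.
\end{proof}

The next lemma is proved with a Margulis function, as in \cite{EMM}.

\begin{lem}\label{l:thin}
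Let $\omega$ be a target. In a cusp model, let $Z_b$ be the $1$-periodic set of $x\in\R$ such that the geodesic $x+ie^{-t}$, $0\le t\le b$, spends time at most $\alpha_0b$ in $\omega$. If $\alpha_0,\kappa\in(0,1)$ are small enough, then
\[
|Z_b(\delta)\cap[0,1]|\le C\delta e^{b}e^{-\kappa b},\qquad b\ge0,\quad\delta\ge e^{-b}.
\]
\end{lem}

\begin{proof}
For a dyadic interval $I$ with center $x_I$, put $z_I=x_I+i|I|$ and $V(I)=e^{H(z_I)/2}$. Let $s$ be a large multiple of $\log2$. Starting from $[0,1]$, we subdivide repeatedly as follows.

If $H(z_I)>s+2$, divide $I$ into $e^s$ equal parts $I'$. All the $z_{I'}$ lie in the horoball containing $z_I$. By \eqref{e:horo}, $V(I')/V(I)=e^{-s/2}|z_I-p|/|z_{I'}-p|$, which has mean at most $Cse^{-s/2}\le\frac12$.

Otherwise apply Lemma~\ref{l:front} with $D=s+2$ to the front $I+i|I|$. Divide $I$ into $e^{s'}$ equal parts, where $s'\ge\max\{s,T_0,\log(4/\nu)\}$ is a fixed multiple of $\log 2$. Mark the parts contained in the subarc given by that lemma. They are a proportion at least $\nu/2$ of all parts, and $V(I')\le C$ for every part.

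Let $F(I)=(V(I)+B)2^{-k(I)}$, where $k(I)$ counts the marked intervals containing $I$. If $B$ is large, then in both cases the mean of $F(I')$ is at most $(1-c)F(I)$, with a fixed $c>0$. After $n=\lfloor b/s'\rfloor$ steps all intervals have length at least $e^{-b}$, and those meeting $Z_b$ have $k(I)\le\alpha_0b/\nu$. Their total length is therefore at most $C(1-c)^n2^{\alpha_0b/\nu}\le Ce^{-\kappa b}$. The lemma follows.
\end{proof}

\section{Scattering resolvent and spherical means}

The injectivity radius will be as small as a power of $h$ on the relevant part of $M$, so we work with invariant kernels on $\HH$. Throughout, $h>0$ is small and
\[
m:=\log(1/h),\qquad \tau:=m/100 .
\]

\subsection{A calculus of oscillatory kernels}
A function is \emph{tame} if it and all its covariant derivatives are bounded, uniformly in $h$ and in any other parameters. A kernel on $\HH\times\HH$ is \emph{negligible} if it is supported in $\{d\le Cm\}$ and is $O(h^\infty)$. Here $O(h^\infty)$ means $O(h^N)$ with $N$ as large as we wish, asymptotic expansions being truncated accordingly. Balls of radius $Cm$ have area $O(h^{-C})$. So by Schur's test a negligible kernel has norm $O(h^\infty)$ on $L^2(\HH)$, and also on $L^2(M)$ if it is $\Gamma$-invariant.

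A kernel is \emph{local} if it is supported in $\{d\le C\}$ modulo a negligible kernel. For a function $f$ on $M$ and balls $B(o,R)\subset\HH$, unfolding gives $\int_M\|f\|^2_{L^2(B(o,R))}\,do=c_R\|f\|^2_{L^2(M)}$. Consequently, a $\Gamma$-invariant local kernel $G$ satisfies
\begin{equation}\label{e:transfer}
\|G\|_{L^2(M)\to L^2(M)}\le C\sup_o\|\one_{B(o,1)}G\|_{L^2(\HH)\to L^2(\HH)}+O(h^\infty).
\end{equation}
The same holds with $\HH$ in place of $M$.

\begin{defi}
For $10\le t\le Cm$, let $\K_t$ be the class of kernels
\[
A(z,w)=h^{-1/2}e^{-t/2}e^{id(z,w)/h}a(z,w),
\]
where the amplitude $a$ is tame and supported in $\{|d-t|\le C,\ d\ge9\}$. We think of $(z,w)$ as the geodesic segment from $w$ to $z$.
\end{defi}

\begin{lem}\label{l:ibp}
Let $5\le t\le0.96m$, $c>0$, $p\in\HH$ and $q\in\HH\cup\partial\HH$. For $q\in\partial\HH$, let $d(\cdot,q)$ be a Busemann function. Let $a$ be tame and supported in a ball of radius $Cm$. Suppose that each $w\in\supp a$ is at distance at least $t$ from $p$ and $q$, and sees them at an angle $\theta(w)\ge ce^{-t}$. Then
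\[
\int e^{i(d(w,p)-d(w,q))/h}a(w)\,dw=O(h^\infty).
\]
\end{lem}

\begin{proof}
Let $\phi$ be the phase. Then $|\nabla\phi|=2\sin(\theta/2)$. In the disc model centered at $w$, the function $d(z,p)-d(0,p)$ is smooth on $\{|z|\le\frac12\}\times\{\frac34\le|p|\le1\}$. Hence $|\nabla^k\phi(w)|\le C_k|p-q|\le C_k'\theta(w)$ for $k\ge1$. Each integration by parts gains $h/\theta\le Ch^{0.04}$.
\end{proof}

\begin{lem}\label{l:calc}
1. If $A_j\in\K_{t_j}$ has amplitude $a_j$, then $A_2A_1\in\K_{t_1+t_2}$ modulo a negligible kernel. Its amplitude is supported on pairs $(z,z')$ whose segment contains a point $w$ with $(z,w)\in\supp a_2$ and $(w,z')\in\supp a_1$.

2. If $A\in\K_t$ with $t\le0.95m$, then $A^*A$ and $AA^*$ are local. Moreover $A$ is uniformly bounded on $L^2(\HH)$, and on $L^2(M)$ if it is $\Gamma$-invariant.
\end{lem}

\begin{proof}
1. The phase $d(z,w)+d(w,z')$ has tame differential, and its gradient in $w$ is bounded below when $w$ is at distance at least $1$ from the segment. Near the segment use Fermi coordinates. The longitudinal variable ranges over an interval of bounded length. In the transversal variable the phase has a single critical point, on the segment, with value $d(z,z')$ and second derivative $\coth d(z,w)+\coth d(w,z')\in[2,3]$. Stationary phase in that variable gives the claim.

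2. If $w,w'$ are both at distance $t+O(1)$ from $z$ and are seen from $z$ at an angle at most $e^{-t}$, then $d(w,w')\le C$. So Lemma~\ref{l:ibp} gives locality. By \eqref{e:transfer} it remains to bound $A\chi$ on $L^2(\HH)$ for tame $\chi$ supported in a ball $B(o,1)$. Write $z=(s,x)$ in polar coordinates at $o$, so that $dz\asymp e^t\,ds\,dx$ and $s=t+O(1)$. For fixed $s$, let $G:L^2(\HH)\to L^2(\mathbb S^1)$ have kernel $e^{t/2}A((s,x),w)\chi(w)$. The phase of $GG^*$ has $w$-gradient $\asymp|x-x'|$ and higher $w$-derivatives $O(|x-x'|)$. Thus $GG^*$ has kernel $O(h^{-1}(1+|x-x'|/h)^{-2})$, and Schur's test applies.
\end{proof}

We will cut kernels using the following \emph{smoothing}. Given a $\Gamma$-invariant Borel set of pairs $(z,w)$, convolve its indicator function in both variables with a smooth radial probability density supported in a ball of small fixed radius $\rho$. The result is $\Gamma$-invariant and tame, uniformly in the set, and partitions become partitions of unity. Moving the endpoints of a long segment by $\rho$ moves its velocity curve by $O(\rho)$. We always take $\rho\ll\vartheta$.

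\subsection{An identity for the resolvent}
Fix $0\le\psi\in C_c^\infty((-\rho,\rho))$ with integral $1$. For $10\le t\le\tau$ let $K_t\in\K_t$ have amplitude $\psi(d-t)$. This kernel is radial, so it acts on each solution of $-\Delta u=(\frac14+\lambda^2)u$ by a scalar $k_t(\lambda)$. The spherical function at distance $s\ge1$ is
\[
\Big(\frac{2}{\pi\lambda\sinh s}\Big)^{1/2}\Big(\cos(\lambda s-\tfrac\pi4)+O\big(e^{s|\Im\lambda|}/|\lambda|\big)\Big).
\]
Integrating it against $K_t$, we obtain
\begin{equation}\label{e:k}
|k_t(\lambda)|\asymp e^{t\Im\lambda}\qquad\text{when }\Re\lambda=1/h,\quad|\Im\lambda|\le\tfrac14 .
\end{equation}

Let $r$ be the distance to the convex core, and fix $R\ge2$. Let $\chi_0:M\to[0,1]$ be tame, equal to $1$ on $\{H\le m+1,\ r\le R+1\}$, and supported in $\{H\le m+2,\ r\le R+2\}$.

\begin{lem}\label{l:res}
Suppose that $\lambda$ is as in \eqref{e:k} and is not a resonance, and put $\sigma=\max\{0,-\Im\lambda\}$. Let $u=R(\lambda)f$, where $f$ is supported in a fixed compact subset of $\{r<R-1\}$. Then
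\[
\big\|\chi_0u-k_\tau(\lambda)^{-1}\chi_0K_\tau\chi_0u\big\|\le Ch\tau e^{2\sigma\tau}\|f\|+O(h^\infty)\|\chi_0u\| .
\]
\end{lem}

\begin{proof}
1. The function $k_\tau$ is even, entire of exponential type at most $\tau+1$, and uniformly bounded on $\R$ by Lemma~\ref{l:calc}. Hence $|k_\tau(\zeta)|+\tau^{-1}|k_\tau'(\zeta)|\le Ce^{(\tau+1)|\Im\zeta|}$. The even entire function
\[
q(\zeta)=\frac{k_\tau(\lambda)-k_\tau(\zeta)}{\zeta^2-\lambda^2}
\]
is therefore $O(h\tau e^{\tau|\Im\lambda|})$ on $\R\cup i[-\frac12,\frac12]$. This bounds $Q=q(\sqrt{-\Delta-1/4})$ on $L^2(M)$. By finite speed of propagation $Q$ is properly supported, so
\[
k_\tau(\lambda)u=K_\tau u+Qf .
\]
By \eqref{e:k} it remains to prove that $\|\chi_0K_\tau(1-\chi_0)u\|=O(h^\infty)\|\chi_0u\|$. We treat each end separately. The formulas for $u$ used below hold for $\Im\lambda>\frac12$, and then by analytic continuation.

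2. High in a cusp, with $y=\Im z$, the zeroth Fourier coefficient of $u$ is $c_0y^{1/2+i\lambda}$, where $|c_0|\le C\|\chi_0u\|$. Every other coefficient $v_n$ decays as $y\to\infty$ and solves $v_n''=(4\pi^2n^2-(\frac14+\lambda^2)y^{-2})v_n$. For $y\ge1/h$ we get $(|v_n|^2)''\ge|v_n|^2$, and so $|v_n(y+s)|^2\le e^{-s}|v_n(y)|^2$ for $s\ge 0$. Thus the sum $u'$ of the nonzero modes satisfies
\begin{equation}\label{e:agmon}
\|(1-\chi_0)u'\|=O(h^\infty)\|\chi_0u\| .
\end{equation}
The contribution of the zeroth mode at $z\in\supp\chi_0$ is an integral over points $w$ of height at least $m+1$, with phase $d(z,w)+\log\Im w$ in the cusp model of the horoball containing $w$. The angle at $w$ between $z$ and $\infty$ is at least $e^{-\tau}$, since otherwise $H(z)\ge m+\tau-C$. By Lemma~\ref{l:ibp} this contribution is $O(h^\infty)|c_0|$ pointwise, which suffices as $\supp\chi_0$ has bounded area.

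3. A funnel lifts to half-planes with cyclic stabilizers. Fix one, with stabilizer $\Gamma'$, and extend $r$ from it as the signed distance to its boundary. Let $\chi_1$ be a function of $r$ vanishing for $r\le R-1$ and equal to $1$ for $r\ge R$. On the cylinder $\Gamma'\backslash\HH$, the function $\chi_1u$ is obtained by applying the resolvent of the cylinder to $[-\Delta,\chi_1]u$, which has norm $O(h^{-1})\|\chi_0u\|$. That resolvent has kernel $\sum_{\gamma\in\Gamma'}G(d(w,\gamma w'))$, where
\[
G(d)=\frac{e^{i\lambda d}}{4\pi}\int_0^\infty\frac{e^{i\lambda s}\,ds}{\sqrt{\sinh(d+s/2)\sinh(s/2)}} .
\]
For $d\ge1$, the function $e^{-id/h}G(d)$ and its derivatives are $O(e^{-d/4})$, which is summable over $\Gamma'$. It therefore suffices to bound below the $w$-gradient of $d(z,w)+d(w,w')$ when
\[
R-1\le r(w')\le R,\quad r(w)\ge R+1,\quad r(z)\le R+2,\quad |d(z,w)-\tau|\le1 .
\]
Along any geodesic, $y=\sinh r$ solves $y''=y$. On the geodesic from $w'$ to $w$ this gives $y'(w)\ge(y(w)^2-y(w')^2)^{1/2}$, so $r'(w)\ge c>0$. On the geodesic from $w$ to $z$ it gives $y'(w)<0$, because $\tau$ is large. So the derivative of the phase along $\nabla r$ is at least $c$, and integration by parts finishes the proof.
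\end{proof}

\section{Uncertainty principles on the line}

Let $\F$ be the unitary Fourier transform. For compact $X,Y\subset\R$ and $s\le t$, define
\[
N(s,t):=\sup_{I,J}\big\|\one_{I\cap X(e^{-t})}\,\F\,\one_{J\cap Y(e^{s})}\big\|\le1,
\]
where $I,J$ range over closed intervals with $|I|=e^{-s}$ and $|J|=e^t$. The first lemma allows us to treat different ranges of scales separately.

\begin{lem}\label{l:sub}
There is an absolute constant $C_*\ge1$ such that $N(s,u)\le C_*N(s,t)N(t,u)$ for $s\le t\le u$.
\end{lem}

\begin{proof}
Rescale so that $t=0$. Let $X_1=I\cap X(e^{-u})$ and $Y_1=J\cap Y(e^s)$ be sets occurring in $N(s,u)$. Write $x=n+x'$ and $y=k+y'$ with $n,k\in\mathbb Z$ and $x',y'\in[0,1)$, so that
\[
e^{-ixy}=e^{-ix'k}e^{-ink}e^{-iny'}e^{-ix'y'}.
\]
Expanding the last factor in its power series, we may drop it at the cost of a factor $e$. The remaining operator is a composition of three maps. The middle one is multiplication by $e^{-ink}$. The first acts, for each $k$, on functions supported in $(Y_1-k)\cap[0,1)$ by
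\[
f\mapsto\Big(\int e^{-iny'}f(y')\,dy'\Big)_{n\in\mathcal N},\qquad \mathcal N=\{n:[n,n+1)\cap X_1\ne\emptyset\}.
\]
For each $n\in\mathcal N$ choose $c_n\in X$ with $|c_n-n|\le2$. For $v\in[0,1]$ write $e^{-iny'}=e^{-i(c_n+v)y'}e^{i(c_n+v-n)y'}$, expand the second factor, and take the $L^2$ norm in $v$. The intervals $c_n+[0,1]$ lie in $X(1)$, have bounded overlap, and are covered by a bounded number of translates of $I$. So the first map has norm at most $CN(s,0)$. For each $n$, the adjoint of the third map has the same form with the two sets exchanged, and has norm at most $CN(0,u)$.
\end{proof}

We say that $X$ is \emph{$\nu$-porous at $x$ on scale $\delta$} if each of $(x-\delta,x)$ and $(x,x+\delta)$ contains an open interval of length $\nu\delta$ disjoint from $X$. We call these intervals holes. In the next lemma it is important that $C$ does not depend on $\nu$.

\begin{lem}\label{l:por}
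There is an absolute constant $C$ with the following property. Let $\nu,\varepsilon\in(0,\frac12)$ and $\ell\ge\ell_0(\nu,\varepsilon)$, and let $X,Y$ be compact. Suppose that at each of its points $X$ is $\nu$-porous on scale $e^{-j}$ for all but $\varepsilon\ell$ integers $j\in[0,\ell]$. Suppose the same for $Y$ with the scales $e^j$. Then $\|\one_X\F\one_Y\|\le C\sqrt\varepsilon$.
\end{lem}

\begin{proof}
Let $\|f\|=1$ and $\supp\hat f\subset Y$. We must bound $\|f\|_{L^2(X)}$. Put $W_0=\nu^{-1}\varepsilon^{-1/2}$, and let $k$ be an integer to be chosen depending on $\nu,\varepsilon$. Constants without subscripts are absolute.

1. Fix $j$, and dilate so that the scales $e^{\mp j}$ become $1$. Let $X_j\subset X$ be the compact set where $X$ is $\nu$-porous on this scale. For each integer $n$ such that $X_j$ meets $[n,n+1]$, take the left hole of the leftmost point of the intersection and the right hole of the rightmost one. Let $\Omega_n\subset[n-1,n+2]$ be the union of their middle thirds. Let $\chi_n$ equal $1$ between these thirds and $0$ beyond them, and interpolate linearly. Fix a Schwartz function $w$ with $\supp\hat w\subset[-1,1]$ and $w\ge1$ on $[-1,2]$, and put $f_n=w(\cdot-n)f$. Then $\sum\|f_n\|^2\le C$. With $\delta(\xi)=\min\{\dist(\xi,Y),e^k\}$, we claim that
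\begin{equation}\label{e:tail}
\|e^{\nu\delta/100}\widehat{\chi_nf_n}\|\le C\|f_n\|+C_k\|f\|_{L^2(\Omega_n)} .
\end{equation}

For $40/\nu\le s\le e^k$, let $p=\lfloor\nu s/40\rfloor$. Let $\chi_{n,s}$ be the indicator function of the interval between the centers of the two holes, convolved $p$ times with the uniform probability measure on $[-6/s,6/s]$. (These are Ehrenpreis's cutoffs.) Then $\chi_n-\chi_{n,s}$ vanishes outside $\Omega_n$, and
\[
\int_{|\zeta|\ge s/2}|\widehat{\chi_{n,s}}|\,d\zeta\le C\int_{s/2}^\infty\Big(\frac{s}{6\zeta}\Big)^p\frac{d\zeta}\zeta\le C3^{-p}.
\]
Since $\supp\hat f_n\subset Y(1)$, Young's inequality gives
\[
\|\widehat{\chi_nf_n}\|_{L^2(\delta\ge s)}\le C3^{-\nu s/40}\|f_n\|+C\|f\|_{L^2(\Omega_n)} .
\]
On $\{s\le\delta<2s\}$ the weight in \eqref{e:tail} is at most $e^{\nu s/50}$, and on $\{\delta<40/\nu\}$ it is bounded. Summing over $s=2^i\cdot40/\nu$ proves \eqref{e:tail}.

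2. The Fourier transform $v$ of $(\chi_nf_n)(\cdot+n-1)$ is bounded and holomorphic in the lower half-plane. Let $P(\xi)=\frac1{\pi(1+\xi^2)}$ and $W_j=P*\delta$. Subharmonicity and Jensen's inequality give
\[
|v(\xi-i)|\le\exp(P*\log|v|)(\xi)\le e^{-\nu W_j(\xi)/100}\,P*\big(e^{\nu\delta/100}|v|\big)(\xi).
\]
The left side is $|\widehat{\psi_nf}(\xi)|$, where $\psi_n(x)=e^{n-1-x}w(x-n)\chi_n(x)$. Thus \eqref{e:tail} implies
\begin{equation}\label{e:high}
\sum_n\|\widehat{\psi_nf}\|^2_{L^2(W_j\ge W_0)}\le Ce^{-\nu W_0/50}+C_k\|f\|^2_{L^2(\bigcup\Omega_n)} .
\end{equation}

3. Write $f=f'+f''$, where $\hat f'=\one_{\{W_j<2W_0\}}\hat f$. Let $\varphi$ be a Schwartz function with integral $1$ and Fourier support in $[-1,1]$, and put $\tilde\psi_n=\psi_n*W_0\varphi(W_0\,\cdot)$. Since $W_j$ is $1$-Lipschitz, $\widehat{\tilde\psi_nf''}$ vanishes on $\{W_j<W_0\}$. The map $x\mapsto(\psi_n(x))_n\in\ell^2$ is bounded and $C/\nu$-Lipschitz, so $\sum|\psi_n-\tilde\psi_n|^2\le C(\nu W_0)^{-2}=C\varepsilon$. Hence
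\[
\sum_n\|\widehat{\psi_nf}\|^2_{L^2(W_j<W_0)}\le C\|f'\|^2+C\varepsilon .
\]
We have $\psi_n\ge e^{-2}$ on $X_j\cap[n,n+1]$. Adding \eqref{e:high} and undoing the dilation, we find
\begin{equation}\label{e:onej}
\|f\|^2_{L^2(X_j)}\le C\varepsilon+C\|\hat f\|^2_{L^2(Y_j)}+C_k\|f\|^2_{L^2(E_j)},
\end{equation}
where $Y_j=\{y\in Y:W_j(e^{-j}y)<2W_0\}$ and $E_j=\{\frac\nu3e^{-j}\le\dist(\cdot,X)\le e^{-j}\}$.

4. Let $y\in Y$ and $0\le i<k$. If $Y$ is $\nu$-porous at $y$ on scale $e^{j+i}$, then the middle third of a hole contributes at least $\nu^2/(18\pi)$ to $W_j(e^{-j}y)$. As $i$ varies, these thirds overlap at most $C_\nu$ times. So we can choose $k$ such that $y\notin Y_j$ whenever porosity holds for at least half of these $i$. Each $y\in Y$ then belongs to $Y_j$ for at most $2\varepsilon\ell+k+1$ values of $j\in[0,\ell]$. Each point of $\R$ belongs to at most $C_\nu$ sets $E_j$, and each point of $X$ belongs to at least $\ell/2$ sets $X_j$. Summing \eqref{e:onej} over $j$ gives $\|f\|^2_{L^2(X)}\le C\varepsilon+C_{\nu,\varepsilon}/\ell$.
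\end{proof}

The last lemma deals with curved progressions.

\begin{lem}\label{l:curve}
Let $Z\subset\R$ be $1$-periodic, let $0<\delta<1$, and let $g\in C^2([0,1])$ satisfy $|g''|\ge G>0$. If $X\subset[0,1]$ and $g(X)\subset Z(\delta)$, then
\[
\|\one_X\F\one_Y\|^2\le|Z(2\delta)\cap[0,1]|+C\delta^{-1}G^{-1/2}|Y| .
\]
\end{lem}

\begin{proof}
Mollifying $\one_{Z(2\delta)}$ at scale $\delta$ gives a function $\sum c_ke^{2\pi ikx}\ge\one_{Z(\delta)}$ with $c_0=|Z(2\delta)\cap[0,1]|$ and $\sum|c_k|\le C/\delta$. For $k\ne0$, van der Corput's lemma gives $|\int_0^1e^{2\pi ikg(x)+i\zeta x}\,dx|\le CG^{-1/2}$ for all $\zeta\in\R$. So if $f$ is supported in $Y$,
\[
\|\F f\|^2_{L^2(X)}\le\sum_kc_k\int_0^1e^{2\pi ikg}|\F f|^2\,dx\le c_0\|f\|_{L^2}^2+C\delta^{-1}G^{-1/2}\|f\|_{L^1}^2 ,
\]
and $\|f\|_{L^1}^2\le|Y|\,\|f\|_{L^2}^2$.
\end{proof}

\section{Reduction to the fractal uncertainty principle}

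Put $S:=10^8$ and $T:=S\tau=10^6m$. Both theorems follow from one operator norm bound.

\begin{prop}\label{p:key}
For each target $\omega$ there are $\alpha,\beta_0>0$ with the following property. Let $A_1,\dots,A_S\in\K_\tau$ be $\Gamma$-invariant. Suppose that every segment in the support of their amplitudes has length in $[\tau-1,\tau+1]$, lies in $\{H\le2m\}$, and spends time at most $\alpha\tau$ in $\omega$. Then
\[
\|A_S\cdots A_1\|_{L^2(M)\to L^2(M)}\le Ch^{\beta_0}.
\]
\end{prop}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{t:gap}]
Let $\omega$ consist of the vectors based in $\{r>1\}$. In the setting of Lemma~\ref{l:res}, put $A=\chi_0K_\tau\tilde\chi_0$, where $\tilde\chi_0$ is tame, equal to $1$ on $\supp\chi_0$, and supported in $\{H\le m+3,\ r\le R+3\}$. Along geodesics $r$ is convex, and $(\sinh r)''=\sinh r$ where $r>0$. So the segments in the support of $A$ spend time $O_R(1)$ in $\omega$, and Proposition~\ref{p:key} applies to $A^S$ for small $h$. Iterating Lemma~\ref{l:res} $S$ times gives
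\[
\|\chi_0u\|\le Ce^{\sigma T}h^{\beta_0}\|\chi_0u\|+Ce^{\sigma(T+\tau)}h\tau\|f\| .
\]
Let $\beta=\min\{\frac14,10^{-7}\beta_0\}$, which does not depend on $R$. If $|\Im\lambda|\le\beta$ and $h$ is small, the first term on the right is absorbed. This proves \eqref{e:main} for large $\Re\lambda$ away from resonances, so $\chi R(\lambda)\chi$ has no poles there. Negative $\Re\lambda$ is handled by conjugation, and $\Im\lambda>\beta$ by the spectral theorem.

Finally, the leading Laurent coefficient of $R$ at a pole has a kernel which is an eigenfunction, hence real analytic, in each variable. So each resonance is a pole of $\chi R\chi$ for every $\chi\not\equiv0$, and $C_0$ can be taken independent of $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cusp}]
Let $h=1/\lambda$ and $\|u\|=1$. Choose a small target $\omega$ and a compactly supported semiclassical pseudodifferential operator $P$, microlocally equal to $1$ near $\overline\omega$ and microlocalized in $\{b\ne0\}$. By ellipticity it suffices to bound $\|Pu\|$ from below.

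Let $\alpha$ be given by Proposition~\ref{p:key} for the target $\omega_4$. Let $a$ be the smoothing of the set of segments which spend time at most $\alpha\tau/2$ in $\omega_3$. Write $K_\tau=A'+B$, multiplying the kernel by $a$ and by $1-a$. Proposition~\ref{p:key} applies to the $S$-th power of $A=\chi_0A'\chi_0$. The zeroth Fourier coefficients of $u$ vanish, so \eqref{e:agmon} holds for $u$ itself. From $K_\tau u=k_\tau(\lambda)u$ and \eqref{e:k} we get
\[
\|u-k_\tau(\lambda)^{-1}Au\|\le C\|Bu\|+O(h^\infty).
\]
Iterating, we find $\|Bu\|\ge c>0$ for small $h$. It remains to show that $\|Bu\|\le C\|Pu\|+O(h^\infty)$.

Let $\chi_o$ be the radial density used for smoothing, centered at $o$, so that $\int_{\HH}\chi_o\,do=1$. Since $B^*B$ is local, unfolding and the Cauchy--Schwarz inequality give
\[
\|Bu\|^2\le C\int_M\|B\chi_ou\|^2_{L^2(\HH)}\,do+O(h^\infty).
\]
Let $E_{o,t}$ be the set of $z$ such that the geodesic from $o$ to $z$ is in $\omega_1$ at time $t$. Each $z\in\supp(B\chi_ou)$ belongs to $E_{o,t}$ for a set of $t\in[10,\tau-10]$ of measure at least $\alpha\tau/3$. So it suffices to bound $\int_M\|\one_{E_{o,t}}B\chi_ou\|^2\,do$ uniformly in such $t$. We use
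\[
\overline{k_t(\lambda)}\,u=K_t^*Pu+K_t^*(1-P)u .
\]
Modulo a negligible kernel, $(1-P^*)K_t$ lies in $\K_t$, with amplitude supported on segments $(w',w)$ whose final velocity is not in $\omega$. If $w\in\supp\chi_o$ and $z\in E_{o,t}$, then $w$ sees $z$ and such a $w'$ at an angle at least $\rho e^{-t}$. Otherwise that final velocity would be within $O(\rho)$ of $\omega_1$. By Lemma~\ref{l:ibp}, the kernel of $\one_{E_{o,t}}B\chi_oK_t^*(1-P)$ is negligible. The other term contributes at most
\[
C\int_M\|\chi_oK_t^*Pu\|^2_{L^2(\HH)}\,do\le C\|Pu\|^2 .\qedhere
\]
\end{proof}

\subsection{From kernels to the Fourier transform}
We turn to the proof of Proposition~\ref{p:key}. Let $A_\pm\in\K_{0.95m}$ be $\Gamma$-invariant, with amplitudes $a_\pm$. For $o\in\HH$, let $X_o\subset\mathbb S^1$ be the set of directions at $o$ of the points $z$ such that $(z,w)\in\supp a_+$ for some $w\in\overline{B(o,2)}$. Define $Y_o$ in the same way from the points $z'$ with $(w,z')\in\supp a_-$. For $y_0\in Y_o$ and a large constant $C$, put
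\begin{equation}\label{e:XY}
X=\big\{\cot\tfrac{x-y_0}2:x\in X_o\big\}\cap[-C,C],\qquad
Y=\big\{\tfrac{y-y_0}h:y\in Y_o,\ |y-y_0|\le2h^{1/2}\big\}.
\end{equation}
From now on $N(s,t)$ refers to the pair of sets $X(h^{0.47})$, $Y$.

\begin{lem}\label{l:red}
We have $\|A_+A_-\|^2_{L^2(M)\to L^2(M)}\le C\sup_{o,y_0}N(0,m/2)+O(h^\infty)$.
\end{lem}

\begin{proof}
1. The left side is the spectral radius of $(A_+^*A_+)(A_-A_-^*)$, a product of two bounded local operators. Insert a partition of unity between them and use \eqref{e:transfer}. It then suffices to bound $\|A_+\chi A_-\|$ on $L^2(\HH)$, for tame $\chi$ supported in $B(o,1)$, by the right side.

Cut $a_+(z,w)$ and $a_-(w,z')$ off to $w\in B(o,2)$ and expand them in Fourier series in $w$, in a chart. The coefficients decay rapidly, and vanish unless the direction of $z$ is in $X_o$, respectively that of $z'$ is in $Y_o$. Write $z=(t,x)$ and $z'=(t',y)$ in polar coordinates, and fix $t,t'$. The area form cancels the factors $e^{-0.95m/2}$. We are left with operators from $L^2(Y_o)$ to $L^2(X_o)$ with kernels
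\[
h^{-1}\int e^{i(d(z,w)+d(w,z'))/h}\chi(w)e^{ik\cdot w}\,dw .
\]
By stationary phase these equal $h^{-1/2}e^{id(z,z')/h}b_k(x,y)+O(h^\infty)$, where $b_k$ is smooth and vanishes on a fixed neighborhood of the diagonal. All bounds are polynomial in $k$. Away from the diagonal,
\[
d(z,z')=t+t'+\Phi(x,y)+O_{C^\infty}(h^{1.9}),\qquad\Phi(x,y)=2\log\big|\sin\tfrac{x-y}2\big| .
\]
Expanding the amplitude in Fourier series in $(x,y)$, we reduce to $\|\one_{X_o}\mathcal B\one_{Y_o}\|$. Here $\mathcal B$ has kernel $h^{-1/2}e^{i\Phi/h}\chi'(x,y)$, with $\chi'$ a fixed cutoff vanishing near the diagonal.

2. Replace $\one_{X_o}$ by a cutoff $\chi_X\ge\one_{X_o}$ supported within $h^{0.48}$ of $X_o$, whose $k$-th derivative is $O(h^{-0.48k})$. Integration by parts in $x$ shows that the kernel of $\mathcal B^*\chi_X^2\mathcal B$ is $O(h^\infty)$ for $|y-y'|\ge h^{1/2}$. Divide the circle into arcs $J$ with lengths in $[h^{1/2},2h^{1/2}]$. By almost orthogonality it suffices to bound each $\|\chi_X\mathcal B\one_{Y_o\cap J}\|$. For $y_0\in Y_o\cap J$,
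\[
\frac{\Phi(x,y)}h=\frac{\Phi(x,y_0)}h-\frac{y-y_0}h\cot\frac{x-y_0}2+\mathcal R .
\]
The function $e^{i\mathcal R}\chi'$ is uniformly smooth in $(x,h^{-1/2}(y-y_0))$, and is removed by one more Fourier expansion. In the variables \eqref{e:XY} we obtain the bound $C\|\one_{X(h^{0.47})}\F\one_Y\|\le CN(0,m/2)$.
\end{proof}

\subsection{Decomposition according to height}
Let $\alpha_0,\kappa$ be given by Lemma~\ref{l:thin} for the target $\omega_3$, and put $\eta=10^{-4}$. We choose the remaining constants in the following order.
\begin{enumerate}
\item A small absolute constant $\varepsilon$. Put $\varepsilon'=\varepsilon\eta/10$ and $i_0=\lceil2S/\varepsilon'\rceil+1$.
\item A large constant $L$, depending on $\alpha_0$ and $\kappa$.
\item Numbers $D_i,\ell_i$ for $i\le i_0$. Here $D_1=10$, the number $\ell_i\ge D_i$ is large depending on $D_i$ and all earlier constants, and $D_{i+1}=2L\ell_i$.
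\item A small constant $\alpha$, depending on $\ell_{i_0}$.
\end{enumerate}
Below, $O(1)$ is independent of $h$, $D_i$ and $\ell_i$. The operator $A_j$ is assigned the time interval $[(j-1)\tau,j\tau]$, and its segments are parametrized by this interval at unit speed, being extended or shortened slightly if necessary.

We split the amplitudes twice, each time by smoothing a partition of the set of segments. First we classify a segment by the set of $i\le i_0$ for which it spends time more than $\varepsilon'\tau$ in $\{D_i-1<H\le D_{i+1}+1\}$. There are at most $2/\varepsilon'$ such $i$. This writes $A_S\cdots A_1$ as a sum of a bounded number of products. For each of these there is an $i$ such that all segments in all $S$ supports spend time at most $\varepsilon'\tau$ in $\{D_i<H\le D_{i+1}\}$. Fix one product and such an $i$. Put $D=D_i$, and choose $\ell\in[\ell_i,2\ell_i]$ with $\tau/\ell\in\mathbb N$. The intervals $[k\ell,(k+1)\ell]\subset[0,T]$ are called \emph{blocks}.

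Next we classify a segment by recording, for each of its blocks,
\begin{enumerate}
\item[(i)] the integer part of $H/\ell$ at the start of the block;
\item[(ii)] whether it spends time at most $\varepsilon\ell$ in $\{H>D+1\}$ during the block;
\item[(iii)] whether it meets $\omega_1$ during the block.
\end{enumerate}
A \emph{type} is a choice of these data for all $S$ factors. Since $H$ is $1$-Lipschitz, there are at most
\begin{equation}\label{e:count}
(Cm)^S\,12^{T/\ell}
\end{equation}
types. Fix one, and denote the corresponding factors again by $A_j$. Their amplitudes are tame uniformly in the type. We will prove that
\begin{equation}\label{e:goal}
\|A_S\cdots A_1\|\le Ce^{-4T/\ell}+O(h^\infty).
\end{equation}
Together with \eqref{e:count}, this gives Proposition~\ref{p:key} with $\beta_0=1/\ell_{i_0}$.

A block is \emph{hit} if the answer to (iii) is yes. It is \emph{low} if it is not hit and the answer to (ii) is yes. A geodesic is \emph{admissible} on $[j_1\tau,j_2\tau]$ if it passes in order through points $w_{j_1},\dots,w_{j_2}$ with each $(w_j,w_{j-1})$ in the support of $A_j$. We parametrize it at unit speed so that it reaches $w_j$ at time $j\tau+O(1)$. If no geodesic is admissible on $[0,T]$, then \eqref{e:goal} follows from Lemma~\ref{l:calc}. Otherwise fix such a geodesic $\gamma_*$, and let $H_*(t)$ be its height. Every admissible geodesic has the following properties on its interval.
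\begin{enumerate}
\item[(a)] Its height differs from $H_*$ by at most $4\ell$.
\item[(b)] In a low block, it spends time at most $\varepsilon\ell+O(1)$ in $\{H>D+2\}$.
\item[(c)] It avoids $\omega_2$, except at times within $O(1)$ of a hit block or of $\tau\mathbb Z$.
\end{enumerate}

An excursion of $\gamma_*$ is \emph{long} if it is contained in $[0,T]$ and rises above height $D_{i+1}$. Its ascent and descent then have length at least $L\ell$. A block is \emph{up} (\emph{down}) if it lies in a long ascent (descent), at distance at least $20\ell$ from both ends of that interval. Let ${\rm Hit},{\rm Lo},{\rm Up},{\rm Dn}$ be the unions of the blocks of each kind. The last three have no block in common. Let ${\rm Bad}$ be the union of the blocks which are not low, up or down. We claim that
\begin{equation}\label{e:bad}
|{\rm Hit}|\le\alpha_0\eta T/10,\qquad|{\rm Bad}|\le\eta T .
\end{equation}
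Near each hit block $\gamma_*$ spends time at least $\vartheta/2$ in $\omega$, which gives the first bound if $\alpha$ is small. For the second, recall \eqref{e:tent} and $H_*\le2m+O(1)$. The blocks meeting an excursion cut by an end of $[0,T]$ have total length at most $9m\le\eta T/10$. The bad blocks meeting long excursions have total length at most $CT/L\le\eta T/4$. In every other bad block which is not hit, $\gamma_*$ spends time at least $\varepsilon\ell/2$ in $\{D_i<H\le D_{i+1}\}$. These blocks have total length at most $2\varepsilon'T/\varepsilon+O(1)\le\eta T/4$. This proves \eqref{e:bad}.

\begin{defi}
A \emph{porous window} is a block $W\subset{\rm Lo}\cup{\rm Up}$ such that $W-m\subset{\rm Lo}\cup{\rm Dn}$.

A long descent $[t_e-a,t_e]$ is \emph{matched} if, with $b=a/50$,
\begin{equation}\label{e:match}
\big|[t_e-a,t_e]\setminus({\rm Dn}+m)\big|\le a/100,\qquad\big|{\rm Hit}\cap[t_e,t_e+b]\big|\le\alpha_0b/2 .
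\end{equation}
In that case $[t_e-\frac23a,t_e+b]$ is called a \emph{parabolic window}.
\end{defi}

The next lemma is the dichotomy described in the introduction.

\begin{lem}\label{l:windows}
There are $t_0\in\tau\mathbb Z\cap[m,T-m]$ and nonoverlapping windows in $t_0+[0.07m,0.45m]$ of total length at least $\eta\tau/2$.
\end{lem}

\begin{proof}
We first find nonoverlapping windows of total length at least $\eta T$. Suppose that the porous windows do not suffice. Then by \eqref{e:bad},
\[
\big|(({\rm Lo}\cup{\rm Dn})+m)\setminus{\rm Dn}\big|\le\eta T+|{\rm Bad}|+m\le3\eta T .
\]
Translation preserves measure, so $|{\rm Lo}|\le3\eta T$ and $|{\rm Dn}\setminus({\rm Dn}+m)|\le3\eta T$. Therefore the long descents have total length at least $\frac12(1-4\eta)T$, and all but $7\eta T$ of it lies in ${\rm Dn}+m$. Those violating the first condition in \eqref{e:match} have total length at most $700\eta T$. By Vitali's covering lemma for the intervals $[t_e-a,t_e+b]$, those violating the second have total length at most $310|{\rm Hit}|/\alpha_0\le31\eta T$. So the matched descents have total length at least $T/4$. Vitali's lemma now gives disjoint parabolic windows of total length at least $T/18\ge\eta T$.

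A descent of length $a\ge m/2$ overlaps the translate by $m$ of its own ascent in an interval of length $\min\{2a-m,m\}$, which is disjoint from ${\rm Dn}+m$. Since $a\le2m+O(1)$, a matched descent has $a\le0.51m$. Thus every window has length at most $0.36m$.

Discard the windows not contained in $[2m,T-2m]$, losing length at most $5m\le\eta T/2$. Each remaining window lies in $t_0+[0.07m,0.45m]$ for one of at most $S$ permitted values of $t_0$. The pigeonhole principle finishes the proof.
\end{proof}

\subsection{The gain in a window}
Let $A_+$ be the product of the $95$ factors following time $t_0$, and $A_-$ the product of the $95$ factors preceding it. By Lemma~\ref{l:calc}, modulo negligible kernels they lie in $\K_{0.95m}$ and are supported on admissible geodesics. Fix $o,y_0$ and the sets $X,Y$ of \eqref{e:XY}, and translate time so that $t_0=0$.

\begin{lem}\label{l:gain}
Each window $[t_1,t_2]\subset[0.07m,0.45m]$ satisfies
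\[
C_*^2N(t_1,t_2)\le\exp\Big(-\frac{16S}{\eta}\cdot\frac{t_2-t_1}\ell\Big).
\]
\end{lem}

\begin{proof}
1. We first interpret $X$ and $Y$. The function $\cot\frac{x-y_0}2$ is the boundary coordinate of a half-plane model with $o=i$ and $y_0=\infty$. For $x\in X$ let $\gamma_x(t)=x+ie^{-t}$. For $t\le0$ this geodesic stays within $O(1)$ of the ray from $o$ to $y_0$, and for $t\ge0$ within $O(1)$ of the ray from $o$ to $x$. Each of these rays passes through the far end of an admissible geodesic whose other end is near $o$. So by (a),
\begin{equation}\label{e:close}
|H(\gamma_x(t))-H_*(t)|\le5\ell,\qquad|t|\le0.94m .
\end{equation}
For $0.05m\le t\le0.94m$ the geodesic $\gamma_x$ is within $O(h^{0.05})$ of an admissible one, after a bounded shift of time. It therefore satisfies (b) and (c) there, with $D+3$ and $\omega_{5/2}$ in place of $D+2$ and $\omega_2$.

The rays from $o$ with directions in $Y_o$ have the same properties at the corresponding negative times. The scale $e^{-t}$ in $X$ corresponds to a front at time $t$. The scale $e^t$ in $Y$ is the angle $e^{t-m}$, and corresponds to a front at time $t-m$, moving backwards.

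2. Suppose that $[t,t+\ell]\subset[t_1,t_2]$ is an up block. By \eqref{e:close} and \eqref{e:tent}, each $\gamma_x$ has height at least $14\ell$ at time $t$, and is still ascending in the same horoball at time $t+3\ell$. By \eqref{e:horo}, $x$ is within $e^{-t-3\ell}$ of the base point of that horoball. Points of $X$ within $5e^{-t}$ of each other give the same horoball. Hence
\begin{equation}\label{e:up}
X\text{ meets any interval of length }5e^{-t}\text{ in a set of diameter at most }e^{-t-\ell}.
\end{equation}
Reversing time, we see in the same way that if $[t,t+\ell]-m$ is a down block, then
\begin{equation}\label{e:down}
Y\text{ meets any interval of length }5e^{t+\ell}\text{ in a set of diameter at most }e^{t}.
\end{equation}

3. Let $[t_1,t_2]$ be a porous window. Let $\nu,T_0$ be given by Lemma~\ref{l:front} for the height $D+4$ and both targets $\pm\omega_3$; we may assume $\nu<\frac12$. Suppose that the block $[t_1,t_2]$ is low, and let $x\in X$. By (b), $H(\gamma_x(t_1+j))\le D+4$ for all but $\varepsilon\ell+O(1)$ integers $j\in[0,\ell]$. For such $j$, apply Lemma~\ref{l:front} to the horocyclic fronts over the two intervals of length $e^{-t_1-j}$ adjacent to $x$. Unless $j$ is within $T_0+O(1)$ of $0$ or $\ell$, the resulting subintervals are disjoint from $X$ by (c).

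Passing to $X(2e^{-t_2})$ and replacing $\nu$ by $\nu/2$ costs $O_D(1)$ further scales. Since $\ell$ is large depending on $D$, the sets $I\cap X(2e^{-t_2})$ with $|I|=e^{-t_1}$, dilated by $e^{t_1}$, satisfy the hypothesis of Lemma~\ref{l:por} with parameters $\nu/2$ and $2\varepsilon$. If the block is up, the same follows from \eqref{e:up}. The identical argument applies to $Y$, using the target $-\omega_3$ or \eqref{e:down}. Therefore $N(t_1,t_2)\le C\sqrt\varepsilon$ with $C$ absolute. This gives the claim by the choice of $\varepsilon$.

4. Let $[t_1,t_2]=[t_e-\frac23a,t_e+b]$ be a parabolic window. Since $a\le0.51m$, the whole excursion $[t_e-2a,t_e]$ lies in the range of \eqref{e:close}. So each $\gamma_x$ has an excursion whose endpoints are within $O(\ell)$ of these. Fix an interval $I$ of length $e^{-t_1}$ meeting $X(2e^{-t_2})$, and let $3I$ be its concentric triple. All $x\in X\cap3I$ use the same horoball, since at time $t_1$ their geodesics are deep inside a horoball and at bounded distance from each other. By \eqref{e:horo},
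\[
\varDelta=e^{2a-t_e+O(\ell)},\qquad|x-p|=e^{a-t_e+O(\ell)} .
\]
As $|I|\ll|x-p|$, the second estimate holds on all of $3I$. After rescaling $I$ to $[0,1]$, the cusp coordinate $g$ thus satisfies
\begin{equation}\label{e:g}
|g'|=e^{2a/3+O(\ell)},\qquad|g''|=e^{a/3+O(\ell)} .
\end{equation}

In the cusp model, $\gamma_x$ is a half-circle of radius $e^{a+O(\ell)}$ ending at $g(x)$. After leaving the horoball, it stays within $e^{-a+O(\ell)}<\vartheta/2$ of the vertical geodesic with the same endpoint. By (c) and \eqref{e:match}, during the next $b$ units of time this vertical geodesic spends time at most $\frac23\alpha_0b+O(\ell)\le\alpha_0b$ in $\omega_3$. Here we used $a\ge L\ell$. Thus $g(x)\in Z_b$. By \eqref{e:g}, $g$ maps $I\cap X(2e^{-t_2})$ into $Z_b(\delta)$, where $\delta=e^{-b+C\ell}$.

Next let $|J|=e^{t_2}$. We cover $Y\cap3J$ by intervals of length $e^{t_1}$, passing through the scales one block at a time. By \eqref{e:down}, the number of intervals does not increase across a block contained in ${\rm Dn}+m$. By \eqref{e:match}, the rest of the window has length at most $a/100+b+2\ell$. So $J\cap Y(e^{t_1})$, dilated by $e^{-t_1}$, has measure at most $e^{a/10}$.

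Lemmas~\ref{l:curve} and~\ref{l:thin} now give
\[
N(t_1,t_2)^2\le e^{O(\ell)}\big(e^{-\kappa b}+e^{b}e^{-a/6}e^{a/10}\big)\le e^{O(\ell)}e^{-\kappa a/50}.
\]
For $\ell$ large the constants in $O(\ell)$ are absolute. As $a\ge L\ell$ and $t_2-t_1\le a$, we get $C_*^2N(t_1,t_2)\le e^{-\kappa(t_2-t_1)/200}$ if $L$ is large. This gives the claim once $\ell\ge3200S/(\eta\kappa)$.
\end{proof}

Finally, apply Lemma~\ref{l:sub} at the endpoints of the windows given by Lemma~\ref{l:windows}. Use Lemma~\ref{l:gain} on the windows and $N\le1$ between them. We obtain, uniformly in $o$ and $y_0$,
\[
N(0,m/2)\le\exp\Big(-\frac{16S}{\eta\ell}\cdot\frac{\eta\tau}2\Big)=e^{-8T/\ell}.
\]
By Lemma~\ref{l:red}, $\|A_+A_-\|\le Ce^{-4T/\ell}+O(h^\infty)$. The other factors are bounded by Lemma~\ref{l:calc}, so \eqref{e:goal} holds. This completes the proof of Proposition~\ref{p:key}, and with it the proofs of Theorems~\ref{t:gap} and~\ref{t:cusp}.

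\end{document}
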